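# Nonvanishing of toric periods for class group characters of fixed order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$ be odd, let $F$ be a number field containing $\zeta_n+\zeta_n^{-1}$, and let $\pi$ be a cuspidal representation of $\mathrm{PGL}_2$ over $F$ with $L(\frac12,\pi)\ne0$. We prove that $L(\frac12,\pi_E\otimes\chi)\ne0$ for infinitely many pairs consisting of a quadratic extension $E/F$ and an everywhere unramified anticyclotomic character $\chi$ of exact order $n$. The theorem allows local conditions and gives a power lower bound. The proof compares two expansions of a relative trace formula on an $n$-fold metaplectic cover. In the geometric expansion, the cover attaches a Kummer character to each toric period. The spectral expansion is almost periodic, and it is too large to be accounted for by characters of smaller order. An Eisenstein series on the same cover gives a second nonvanishing theorem, which applies to the pure cubic fields $\mathbb Q(\sqrt[3]m)$.

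## 1. Introduction

Waldspurger's formula [Wa85] turns the nonvanishing of $L(\frac12,\pi_E\otimes\chi)$ into the nonvanishing of a toric period. For trivial $\chi$, Wen [We] derives the formula from a zeta integral whose boundary term is the integral of Suzuki and Wakatsuki [SW] on Bhargava's cubes. The latter sums the periods over all $E$. Suzuki and Wakatsuki use it to show that infinitely many periods are nonzero when $L(\frac12,\pi)\ne0$. For a genus character the $L$-function is a product of two quadratic twists, and nonvanishing follows from [Wa91, FH].

The purpose of this paper is to treat class group characters of higher order. These characters exist only for some $E$, and their $L$-functions do not factor into twists over $F$. A moment calculation is problematic from the outset, since the size of the family is itself a Cohen–Lenstra moment. Our argument evaluates no moment.

Let $F$ be a number field with adele ring $\mathbb A$. Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\mathbb A)$, of any level and archimedean type. For a quadratic extension $E/F$, write $\eta_E$ for its character, $\mathfrak d_E$ for its relative discriminant, and $D_E=N\mathfrak d_E$. A *class character* of $E/F$ is a character of $\mathrm{Cl}(E)$ that is trivial on the image of $\mathrm{Cl}(F)$. Throughout,
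$$n\ge3\ \text{ is odd},\qquad \zeta_n+\zeta_n^{-1}\in F. \tag{1.1}$$
For $n=3$ this is no condition on $F$.

**Theorem 1.1.** *There is an absolute constant $\delta>0$ with the following property. Assume (1.1) and $L(\frac12,\pi)\ne0$. Let $S$ be a finite set of places, and let $\eta_0$ be an idele class character with $\eta_0^2=1$ and $\varepsilon(\frac12,\pi\otimes\eta_0)=1$. For all large $X$, there are at least $X^\delta$ quadratic extensions $E/F$ such that*

1. *$D_E\le X$, and $\eta_{E,v}=\eta_{0,v}$ for $v\in S$;*
2. *$E/F$ has a class character $\chi$ of exact order $n$, trivial at the places above $S$, with*
$$L(\tfrac12,\pi_E\otimes\chi)\ne0 .$$

The choice $\eta_0=1$ is always allowed.

**Corollary 1.2.** *For all large $X$ the following hold.*

(a) *Assume (1.1) and only that $\varepsilon(\frac12,\pi)=1$. Then $\gg X^\delta$ extensions with $D_E\le X$ have a class character $\chi$ of exact order $2n$ with $L(\frac12,\pi_E\otimes\chi)\ne0$.*

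(b) *Let $F$ be arbitrary and $L(\frac12,\pi)\ne0$. Then $L(\frac12,\pi_K)\ne0$ for at least $X^\delta$ non-Galois cubic extensions $K/F$ with $N\mathfrak d_K\le X$ whose discriminant equals that of their quadratic resolvent.*

For example, an elliptic curve over $\mathbb Q$ of analytic rank zero keeps analytic rank zero over infinitely many cubic fields of fundamental discriminant.

The second theorem fixes the quadratic field. For $m\in F^\times$, let $\chi_m$ be the Kummer character of $F(\zeta_n,\sqrt[n]m)/F(\zeta_n)$.

**Theorem 1.3.** *Assume (1.1), and suppose that $F'=F(\zeta_n)\ne F$ and $L(\frac12,\pi_{F'})\ne0$. Then $L(\frac12,\pi_{F'}\otimes\chi_m)\ne0$ for infinitely many $m\in F^\times/F^{\times n}$.*

*In particular, if $F=\mathbb Q$ and $L(\frac12,\pi_{\mathbb Q(\sqrt{-3})})\ne0$, then $L(\frac12,\pi_K)\ne0$ for infinitely many pure cubic fields $K$.*

### Strategy of the proof

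Let $H$ be an inner form of $\mathrm{PGL}_2$, and let $\phi$ be a form on $H$ corresponding to $\pi$. Under (1.1), adjoining $\zeta_n$ gives a quadratic algebra $F'/F$. The $n$-fold cover of $H$ over $F'$ splits over $H(\mathbb A)$, so for a kernel $\mathcal K_f$ on the cover we can form
$$J(f)=\int_{[H]}\int_{[H]}\mathcal K_f(h_1,h_2)\,\phi(h_1)\,dh_1\,dh_2 .$$
We compute $J(f^{(k)})$ in two ways, where $f^{(k)}$ contains the $k$-th power of one Hecke operator. The degree of this power is $Z^2$, with $Z=q^{nk}$.

*The geometric expansion.* The stabilizers of the orbits are tori. Each carries two splittings of the cover, and their ratio is a Kummer character of order dividing $n$. Our test functions make all these characters unramified. For $k=0$ we arrange that a single orbit contributes, with trivial character and nonzero period.

*The spectral expansion.* The normalized Hecke operator is unitary and has pure point spectrum. Hence $J(f^{(k)})/Z$ is almost periodic, and it returns close to its nonzero initial value.

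*The comparison.* A character of order less than $n$ comes from an orbit that is a perfect power. Such orbits are few, and their quadratic orders have large conductor. Waldspurger's formula and subconvexity bound their total contribution by $o(Z)$. So characters of order $n$ must contribute.

### Relation to earlier work

Michel and Venkatesh [MV07] prove nonvanishing for many class group characters of an imaginary quadratic field, without control of the order. Cornut and Vatsal [CV] treat ring class characters of large prime-power conductor.

For characters of fixed order of the base field, the closest result is that of Brubaker, Bucur, Chinta, Frechette and Hoffstein [BBCFH]. When $\zeta_n\in F$, they show that one nonvanishing twist of order $n$ implies infinitely many. Theorem 1.3 is a non-split counterpart. The congruence methods of Fearnley–Kisilevsky–Kuwata [FKK] and Kriz–Nordentoft [KN] give strong results for Dirichlet twists, and [KN] announces a version for ring class characters. Those methods require algebraic $L$-values and produce ramified characters. We know of no earlier theorem of the type of Theorem 1.1.

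Several ingredients are borrowed. Inserting an automorphic form into the trace formula goes back to Zagier, Jacquet–Zagier [JZ] and Zelditch [Ze]. The commutator character of a torus in a cover is what removes the non-$n$-th powers from Flicker's trace formula [Fl]; here those are the terms we want. The fields that occur resemble those in the classical constructions of class numbers divisible by $n$ [Ya].

### Limitations

Condition (1.1) is essential to the method, so over $\mathbb Q$ we reach only the orders $3$ and $6$. We do not remove the hypothesis $L(\frac12,\pi)\ne0$ from Theorem 1.1, although it is necessary in Corollary 1.2(b). The exponent $\delta$ comes from subconvexity and is small.

### Organization

Section 2 treats the cover and its orbits. Section 3 chooses the test functions and gives the geometric expansion, and Section 4 gives the spectral expansion. Section 5 estimates the orbital terms. Section 6 proves Theorem 1.1 and Corollary 1.2, and Section 7 proves Theorem 1.3.

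We write $[H]=H(F)\backslash H(\mathbb A)$ and $H_v=H(F_v)$. At a finite place, $\mathfrak o_v$ is the valuation ring, $\varpi$ a uniformizer and $q_v$ the size of the residue field. The letter $L$ denotes finite $L$-functions and $\Lambda$ completed ones.

## 2. The cover and its Kummer characters

### 2.1. Standard inputs

Let $B$ be a quaternion algebra over $F$ containing a quadratic field $E$. Put $H=B^\times/\mathbb G_m$ and $T=E^\times/\mathbb G_m$.

**(S1) Waldspurger's formula** [Wa85; YZZ, Theorem 1.4]. Let $\phi=\otimes\phi_v$ lie in the Jacquet–Langlands transfer $\pi^B$, and let $\chi$ be a character of $[T]$. Use the Tamagawa measure on $H$ and any Haar measure $dt=\prod dt_v$ on $T(\mathbb A)$. Then
$$\frac{\big|\int_{[T]}\phi\chi\,dt\big|^2}{\langle\phi,\phi\rangle}
=\frac{\operatorname{vol}[T]}4\,\frac{\Lambda_F(2)\,\Lambda(\frac12,\pi_E\otimes\chi)}{\Lambda(1,\pi,\mathrm{Ad})\,\Lambda(1,\eta_E)}\prod_v\alpha_v^\#,$$
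where
$$\alpha_v^\#=\frac{L_v(1,\pi,\mathrm{Ad})L_v(1,\eta_E)}{\zeta_v(2)L_v(\frac12,\pi_E\otimes\chi)}\int_{T_v}\frac{\langle\pi^B_v(t)\phi_v,\phi_v\rangle}{\langle\phi_v,\phi_v\rangle}\chi_v(t)\,dt_v .$$
For unramified data, $\alpha_v^\#=1$. If $L(\frac12,\pi_E)\ne0$, then for a suitable $B\supset E$ the period with $\chi=1$ is nonzero on $\pi^B$ [Wa85, Tu, Sa].

**(S2) Quadratic twists** [FH, Theorem B]. If $\eta_0^2=1$ and $\varepsilon(\frac12,\pi\otimes\eta_0)=1$, then $L(\frac12,\pi\otimes\eta)\ne0$ for infinitely many quadratic $\eta$ agreeing with $\eta_0$ on a given finite set of places.

**(S3) Subconvexity** [MV10, Theorems 1.1 and 1.2]. There is an absolute $\delta_0>0$ such that
$$L(\tfrac12,\pi_E\otimes\chi)\ll_{F,\pi}D_E^{1/2-2\delta_0}$$
for all class characters $\chi$. We take $\delta_0\le\frac18$.

**(S4) Satake parameters.** At an unramified place let $\alpha_v\ge1$ be the larger absolute value of the two Satake parameters of $\pi_v$. Extend $\alpha$ completely multiplicatively to ideals prime to the conductor. Then
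$$\alpha(\mathfrak a)\le N\mathfrak a^{1/4},\qquad \sum_{N\mathfrak a\le Y}\alpha(\mathfrak a)^2\ll Y^{1+\epsilon}.$$
The first bound is in [GJ]. The second holds because $(1-\alpha_v^2q_v^{-s})^{-1}$ is dominated coefficientwise by $\zeta_v(s)L_v(s,\pi\times\pi)$.

### 2.2. The cover and the Galois involution

Put
$$F'=F[x]/\big(x^2-(\zeta_n+\zeta_n^{-1})x+1\big).$$
This is $F(\zeta_n)$ if $\zeta_n\notin F$, and $F\times F$ otherwise. Let $\zeta$ be the class of $x$, and put $\mu=\langle\zeta\rangle$ and $\vartheta=\zeta-\zeta^{-1}$. A bar denotes the nontrivial automorphism of $F'/F$, so $\bar\zeta=\zeta^{-1}$. We write $\mathbb A'$, $F_v'$, $E'$, $B'$ for tensor products with $F'$, and $\mathfrak o_v'$ for the integers of $F_v'$.

In every field factor of an étale $F'_v$-algebra, $\mu$ is the group of $n$-th roots of unity. Let $(a,b)\in\mu$ be the product of the $n$-th Hilbert symbols over the field factors. For ideles we also multiply over all $v$. Transport of structure gives
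$$(\bar a,\bar b)=(a,b)^{-1}. \tag{2.1}$$
Fix an embedding $\mu\subset\mathbb C^\times$.

We use Matsumoto's central extension of $\mathrm{SL}_3(\mathbb A')$ by $\mu$, and its local components [Ma, KP]. It splits uniquely over $\mathrm{SL}_3(F')$, over $\mathrm{SL}_3(\mathfrak o_v')$ for finite $v\nmid n$, and over unipotent subgroups. With a suitable sign convention for the symbol, $\operatorname{diag}(a,1,a^{-1})$ has a lift $d(a)$ satisfying
$$d(a)d(b)=(a,b)\,d(ab),\qquad [d(a),d(b)]=(a,b)^2. \tag{2.2}$$
By (2.1), the bar lifts to an involution of the extension that inverts $\mu$. It preserves the splittings over $\mathrm{SL}_3(F')$ and $\mathrm{SL}_3(\mathfrak o'_v)$, by their uniqueness.

Let $G=\mathrm{Res}_{F'/F}H$. Fix a basis of the trace-zero space $B^0$. The adjoint action embeds $H$ in $\mathrm{SL}_3$, and pulling back gives covers $\widetilde G_v$ and $\widetilde G(\mathbb A)$. For almost all $v$ we have the standard compact subgroups $K_v\subset H_v$ and $K_v'\subset G_v$. We regard $G(F)$ and $K'_v$ as subgroups of the covers. A function is *genuine* if $\mu$ acts by its fixed embedding, and *antigenuine* if it acts by the inverse.

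**Lemma 2.1.** *Every element of $H_v$, or of $H(\mathbb A)$, has a unique lift fixed by the bar. These lifts define a splitting, which agrees with the given ones on $H(F)$ and on $K_v$.*

*Proof.* If the bar multiplies a lift $\tilde h$ by $c\in\mu$, it multiplies $z\tilde h$ by $cz^{-2}$. Since $n$ is odd, exactly one $z\in\mu$ gives a fixed lift. The other assertions follow from uniqueness. ∎

From now on $H(\mathbb A)$ is a subgroup of $\widetilde G(\mathbb A)$.

### 2.3. Orbits and stabilizers

The map $g\mapsto\gamma=g\bar g^{-1}$ embeds $G/H$ in
$$\mathcal X=\{\gamma\in G:\gamma\bar\gamma=1\},$$
on which $H$ acts by conjugation. If $y\in B'^\times$ represents $\gamma$, put $\operatorname{inv}(\gamma)=\operatorname{trd}(y)^2/\operatorname{nrd}(y)$. On $\mathcal X$ this function is fixed by the bar. Let $\iota$ be the main involution of $B$, extended $F'$-linearly.

**Lemma 2.2.** *Let $k$ be $F$ or $F_v$. Suppose that $\gamma\in\mathcal X(k)$ and $\operatorname{inv}(\gamma)=\tau^2$, with $\tau\in k\setminus\{0,\pm2\}$. Then $\gamma$ is represented by*
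$$y=\tfrac12(\tau+\vartheta x),\qquad x\in B^0\otimes k,\qquad \vartheta^2x^2=\tau^2-4,$$
*and $\bar y=y^\iota=y^{-1}$. The stabilizer of $\gamma$ in $H$ is the torus $T$ of $E=k[x]$. The $H(k)$-orbit of $\gamma$ is determined by $\tau^2$.*

*Proof.* Scale a representative $y$ so that its trace is $\tau$. Its norm is then $1$. Both $\bar y$ and $y^\iota$ represent $\gamma^{-1}$ and have trace $\tau$, so they are equal. This gives the formula. Since $\tau\ne0$, an element centralizing $\gamma$ centralizes $y$. Finally, elements of $B^0\otimes k$ with the same nonzero square are conjugate. ∎

**Proposition 2.3.** *Let $g\in G(F)$, and let $\gamma=g\bar g^{-1}$ be as in Lemma 2.2. Assume that $E$ is a field not isomorphic to $F'$. Then*
$$\chi_\gamma(t)=(t,y)^2_{E'},\qquad t\in\mathbb A_E^\times,$$
*is a character of $[T]$. In $\widetilde G(\mathbb A)$ we have*
$$g^{-1}tg\in\chi_\gamma(t)\,H(\mathbb A)\qquad(t\in T(\mathbb A)). \tag{2.3}$$
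*The order of $\chi_\gamma$ is the order of $y$ in $E'^\times/E'^{\times n}$.*

*Proof.* Since $t$ commutes with $\gamma$ in $G(\mathbb A)$, the image of $g^{-1}tg$ there is fixed by the bar. Thus in the cover $g^{-1}tg=c(t)t'$, with $c(t)\in\mu$ and $t'\in H(\mathbb A)$. Applying the bar gives $\bar g^{-1}t\bar g=c(t)^{-1}t'$. Eliminating $t'$, we find $c(t)^2=[t,\gamma]$.

The map $z\mapsto[z,\gamma]$ is a character of $\mathbb A_{E'}^\times$. It is trivial on $E'^\times$ because the cover splits over $G(F)$. The adjoint eigenvalues of $z$ are $1$ and $(z/z^\iota)^{\pm1}$, and those of $\gamma$ are $1$ and $y^{\pm2}$. So (2.2) gives
$$[z,\gamma]=(z,y)^4_{E'}$$
at every place of $E'$ that is split over $F'$. These places have density one, so the identity holds globally. Since $n$ is odd, $c=\chi_\gamma$. In particular $\chi_\gamma$ factors through $[T]$.

By (2.1) and $\bar y=y^{-1}$, we have $(\bar z,y)=(z,y)$. Hence $\chi_\gamma(z\bar z)=(z,y)^4$. Therefore $\chi_\gamma$ has the same order as the character $(\cdot\,,y)$ of $\mathbb A_{E'}^\times$. Kummer theory and class field theory give the last assertion. ∎

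## 3. The distribution and its geometric expansion

Sections 3–6 assume the hypotheses of Theorem 1.1. Implied constants may depend on all the fixed data, but not on the integer $k$ below or on the orbit.

### 3.1. Global data

By (S2), choose a quadratic field $E_0\not\simeq F'$ that agrees with $\eta_0$ on $S$ and has $L(\frac12,\pi_{E_0})\ne0$. By (S1), choose $B\supset E_0$ and a factorizable $\phi\in\pi^B$ with
$$\int_{[T_0]}\phi(t)\,dt\ne0,\qquad T_0=E_0^\times/\mathbb G_m. \tag{3.1}$$

Choose $g_1\in T_0(F')$ such that $\gamma_1=g_1\bar g_1^{-1}$ has infinite order. This is possible because the elements $g_1\bar g_1^{-1}$ are Zariski dense in a one-dimensional torus. Put
$$g_0=g_1^{2n},\qquad \gamma_0=g_0\bar g_0^{-1}=\gamma_1^{2n}.$$
If $y_1$ represents $\gamma_1$, then $y_0=(y_1/y_1^\iota)^n$ represents $\gamma_0$ and satisfies $\bar y_0=y_0^\iota=y_0^{-1}$. So $y_0=\frac12(\tau_0+\vartheta x_0)$ with $\tau_0\in F\setminus\{0,\pm2\}$. Since $y_0$ is an $n$-th power, $\chi_{\gamma_0}=1$.

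Enlarge $S$ so that it contains:

- the archimedean places and those dividing $2n$;
- primes generating $\mathrm{Cl}(F)$;
- a place that is inert in $E_0$ and split in $F'$;
- every place at which $B$, $\phi$ or the basis of $B^0$ is not unramified, or $g_0\notin K_v'$, or $\tau_0$ or $\tau_0^2-4$ is not a unit.

Choose two more primes outside $S$. The prime $\mathfrak w$ is inert in $E_0$ and split in $F'$. The prime $\mathfrak q$ splits completely in $E_0(\zeta_{n^2})$. Put
$$q=N\mathfrak q,\qquad \Sigma=S\cup\{\mathfrak q\}.$$
At $\mathfrak w$ and $\mathfrak q$ we have $G_v=H_v\times H_v$. There we identify $\gamma\in\mathcal X(F_v)$ with its first component.

### 3.2. Test functions

To an antigenuine $f_v\in C_c^\infty(\widetilde G_v)$ attach
$$\Phi_v(g)=\int_{H_v}f_v(gh)\,dh,$$
where $\operatorname{vol}K_v=1$ for $v\notin S$. Every antigenuine function in $C_c^\infty(\widetilde G_v/H_v)$ arises in this way. Functions on $K_v'$ are extended antigenuinely to $\mu K_v'$, and by zero elsewhere.

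*Unramified places.* For $v\notin\Sigma\cup\{\mathfrak w\}$, take $f_v=1$ on $K_v'$.

*The place $\mathfrak w$.* The reduction of $\gamma_0$ lies in a non-split torus of the finite group $\mathrm{PGL}_2(\mathbb F_{\mathfrak w})$. The cuspidal characters take the values $-\theta(\gamma_0)-\theta(\gamma_0)^{-1}$, where $\theta$ is a character of this torus with $\theta^2\ne1$. At most half of all $\theta$ have $\theta(\gamma_0)=\pm i$, and $q_{\mathfrak w}\ge7$. So some cuspidal character $\Theta$ has $\Theta(\gamma_0)\ne0$.

Take $f_{\mathfrak w}=\Theta\otimes\Theta$. It is a positive multiple of a self-adjoint idempotent, and $\Phi_{\mathfrak w}(g)=\Theta(\gamma)/\Theta(1)$ on $K'_{\mathfrak w}$.

*The place $\mathfrak q$.* Let $\xi$ be a character of $\mathbb F_q^\times$ of order $n^2$. View it as a character of the Iwahori subgroup $I\subset K_{\mathfrak q}$, through the ratio of the diagonal entries. Let $\mathcal H$ be the algebra of compactly supported antigenuine functions on the cover of the first factor with $f(igi')=\xi(ii')f(g)$. Convolution is normalized by $\operatorname{vol}I=1$, and the unit is $e_\xi=\xi\mathbf 1_I$. Put $a=\operatorname{diag}(\varpi^{2n},1)$.

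**Lemma 3.1.** *There is $U\in\mathcal H$ such that $|U^k|$ is the characteristic function of $Ia^kI$ for all $k\ge0$, and*
$$U^*U=UU^*=q^{2n}e_\xi .$$

*Proof.* By (2.2), a lift of $a$ commutes with the lifted diagonal torus. It also preserves the unipotent splittings. By the Iwahori factorization, conjugation by this lift preserves both the splitting and $\xi$ on $I\cap a^{-1}Ia$. Hence $IaI$ supports an element $U$ of absolute value one. The lengths of the powers of $a$ add, which gives the assertion about $U^k$.

The affine Weyl group is infinite dihedral, so $Ia^{-1}IaI$ is the union of $I$ and cells $IsI$ with $s$ a reflection. For $t\in I$ diagonal, $\tilde st\tilde s^{-1}\in\mu t^{-1}$. An element of $\mathcal H$ that is nonzero at $\tilde s$ would therefore force $\xi^{2n}=1$, which is false. Thus $U^*U$ is supported on $I$. Its value at $1$ is $[IaI:I]=q^{2n}$. The same argument applies to $UU^*$. ∎

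Take $f^{(k)}_{\mathfrak q}=U^k\otimes e_{\xi^{-1}}$. Then $\Phi_{\mathfrak q}^{(k)}$ is bounded independently of $k$, and it vanishes unless $\gamma\in Ia^kI$. On $K'_{\mathfrak q}$, the function $\Phi^{(0)}_{\mathfrak q}$ is a positive multiple of $e_\xi(\gamma)$.

*The places of $S$.* Choose compact neighbourhoods $C_v$ of $1$ in $H_v$ and $V_v$ of $1$ in $F_v^\times$. Let $\mathcal U_v$ be the neighbourhood of $\gamma_0$ in $\mathcal X(F_v)$ represented by
$$h^{-1}(\tau_0+\lambda\vartheta x_0)h,\qquad h\in C_v,\ \lambda\in V_v.$$
Take $V_v$ so small that the following hold on $\mathcal U_v$:

- the invariant determines $\lambda$;
- the invariant is the square of an element of a fixed compact subset of $F_v\setminus\{0,\pm2\}$;
- the representative $y$ of Lemma 2.2 is an $n$-th power in $F_v'[x]$.

We require $\Phi_v$ to be supported over $\mathcal U_v$. It will be chosen in Proposition 3.3.

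### 3.3. The geometric expansion

Let $f^{(k)}$ and $\Phi^{(k)}$ be the products of these local functions. Put $\mathcal K_f(g',g'')=\sum_{g\in G(F)}f(g'^{-1}gg'')$ and $Z=q^{nk}$. Define
$$J_k=\int_{[H]}\int_{[H]}\mathcal K_{f^{(k)}}(h_1,h_2)\phi(h_1)\,dh_1\,dh_2
=\int_{[H]}\phi(h)\sum_{g\in G(F)/H(F)}\Phi^{(k)}(h^{-1}g)\,dh .$$
Call $\gamma=g\bar g^{-1}$ *$k$-admissible* if $\Phi^{(k)}(h^{-1}g)\ne0$ for some $h\in H(\mathbb A)$.

**Proposition 3.2.** *Let $\gamma$ be $k$-admissible.*

1. *We have $\operatorname{inv}(\gamma)=\tau^2$ for some $\tau\in F$ that is integral outside $\Sigma$. For $v\in S$, $|\tau|_v\asymp|\tau^2-4|_v\asymp1$. Also $|\tau|_{\mathfrak q}\le Z$, with equality if $k\ge1$.*
2. *The algebra $E=F[x]$ is a field not isomorphic to $F'$, and $E_v\simeq E_{0,v}$ for $v\in S$.*
3. *The character $\chi_\gamma$ is a class character, trivial at the places above $S$.*

*There are finitely many $k$-admissible orbits, and $J_k=\sum_\gamma J_{k,\gamma}$, where*
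$$J_{k,\gamma}=\int_{T(\mathbb A)\backslash H(\mathbb A)}W_\gamma(h)\,\Phi^{(k)}(h^{-1}g)\,dh,\qquad W_\gamma(h)=\int_{[T]}\phi(th)\chi_\gamma(t)\,dt. \tag{3.2}$$

*Proof.* If $h^{-1}\gamma h\in K_v'$, it has an integral representative with unit determinant. Then $\operatorname{inv}(\gamma)$ is integral and has even valuation. For $k\ge1$, an element of $Ia^kI$ has a representative with unit trace and determinant of valuation $2nk$. Thus $\operatorname{inv}(\gamma)$ has even valuation outside $S$.

It is also a nonzero square at each place of $S$. Its square root therefore generates an unramified extension in which $S$ splits. This extension is trivial because $S$ generates the class group. This proves (1).

Assertion (2) follows from the shape of $\mathcal U_v$ and the third condition on $S$.

The element $y$ satisfies $y+y^{-1}=\tau$. So it is a unit outside $\Sigma$ and has valuations $\pm nk$ above $\mathfrak q$. It is a local $n$-th power above $S$. The formula for $\chi_\gamma$ now gives (3).

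Finiteness follows from (1) and Lemma 2.2. By (2.3) and antigenuineness,
$$\Phi^{(k)}(h^{-1}t^{-1}g)=\chi_\gamma(t)\Phi^{(k)}(h^{-1}g).$$
Unfolding gives (3.2). The integrals converge absolutely, since $[T]$ is compact and the orbit is closed. ∎

We record the support of the integrand. For $v\notin S$, regard $hK_v$ as a vertex of the tree of $H_v$. Say that it has *level* $i$ if $E_v\cap h\mathrm M_2(\mathfrak o_v)h^{-1}$ is the order of conductor $\varpi^i$. The vertices of a given level form one $T_v$-orbit. Define an ideal $\mathfrak c$ of the ring $\mathfrak o_\Sigma$ of $\Sigma$-integers by
$$(\tau^2-4)\mathfrak o_\Sigma=\mathfrak d_E\,\mathfrak c^2 .$$
Suppose that $\Phi^{(k)}(h^{-1}g)\neq0$.

- For $v\notin\Sigma$, the norm-one element $h^{-1}yh$ is integral, and hence so is $h^{-1}xh$. The level is at most $v(\mathfrak c)$.
- At $\mathfrak q$, for $k\ge1$, the vertex is moved a distance $2nk$ by $\gamma$. This equals the translation length, so the vertex lies on the axis and has level $0$.
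- For $v\in S$, the component of $h$ lies in $T_vb_vC_v$, where $b_v$ depends only on $\gamma$ and $b_v^{-1}T_vb_v=T_{0,v}$.

For $k\ge1$, the product formula gives
$$D_E\,N\mathfrak c^2\asymp Z^2. \tag{3.3}$$
We normalize $dt_v$ for $v\notin S$ by giving the image of $\mathfrak o_{E_v}^\times$ volume one. For $v\in S$ we transport a fixed measure from $T_{0,v}$.

### 3.4. The initial term

**Proposition 3.3.** *The functions $\Phi_v$, $v\in S$, can be chosen so that $J_0\ne0$.*

*Proof.* Consider $J_{0,\gamma_0}$. For $v\notin S$ the element $x_0$ generates the maximal order, so the integrand is supported on $T_{0,v}K_v$. Since $\chi_{\gamma_0}=1$ and $\phi_v$ is spherical, the place $v$ contributes $\int_{K_v}\Phi_v(h^{-1}g_0)\,dh$.

This integral is $1$ at the unramified places and $\Theta(\gamma_0)/\Theta(1)$ at $\mathfrak w$. At $\mathfrak q$, the reduction of $\gamma_0$ lies in exactly two Borel subgroups. The integral is then a positive multiple of $\xi(u)+\xi(u)^{-1}$, where $u$ is the ratio of the eigenvalues. This is nonzero because $\xi$ has odd order.

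For $v\in S$, fix a lift of $g_0$ and a local section of $\widetilde G_v/H_v\to G_v/H_v$ through it. Let $\Phi_v$ restrict on this section to a nonnegative bump function that is positive at $g_0$. If the support is small, then $h\mapsto\Phi_v(h^{-1}g_0)$ is a nonnegative function concentrated near the identity coset of $T_{0,v}\backslash H_v$. Continuity and (3.1) give $J_{0,\gamma_0}\ne0$.

Finally, multiply one archimedean $\Phi_v$ by a smooth function of the invariant. Choose this function to equal $1$ at $\tau_0^2$ and to vanish at the finitely many other $0$-admissible invariants. Then $J_0=J_{0,\gamma_0}$. ∎

We fix this choice.

## 4. The spectral expansion

**Proposition 4.1.** *There are complex numbers $c_j,z_j$, with $\sum_j|c_j|<\infty$ and $|z_j|=1$, such that*
$$J_k=q^{nk}\sum_jc_jz_j^k\qquad(k\ge0).$$
*Consequently the set of $k$ with $|J_k|\ge\frac12|J_0|\,Z$ has bounded gaps.*

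*Proof.* Let $R$ be the right regular representation on the space $L^2$ of genuine square-integrable functions on $G(F)\backslash\widetilde G(\mathbb A)$. We use two standard facts, which hold for finite covers [MW, §I.2]. First, $L^2_{\rm cusp}$ is a Hilbert sum of irreducible representations. Second, for each test function $f$,
$$\|R(f)\varphi\|_\infty\ll_f\|\varphi\|_2\qquad(\varphi\in L^2_{\rm cusp}).$$

*1. Cuspidality.* The sum of $\Theta$ over any coset of a unipotent radical is zero. Hence $\int_Nf_{\mathfrak w}(g'ug'')\,du=0$ for all $g',g''$, where $N$ is a unipotent radical in either factor. Thus $R(f_{\mathfrak w})$ maps $L^2$ into $L^2_{\rm cusp}$.

Let $f$ have component $f_{\mathfrak w}$. The displayed bound then holds on all of $L^2$, for both $f$ and $f^*$. Equivalently, $\mathcal K_f(\cdot,g)$ and $\overline{\mathcal K_f(g,\cdot)}$ are bounded in $L^2_{\rm cusp}$, uniformly in $g$.

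*2. A matrix coefficient.* By [DM], write $f^{(0)}$ as a finite sum $\sum_if_i'*f_i''$. We may take the components of $f_i',f_i''$ at $\mathfrak w$ and $\mathfrak q$ to be multiples of those of $f^{(0)}$. Put $A=q^{-n}R(U\otimes e_{\xi^{-1}})$, and
$$\varphi_i''=\int_{[H]}\mathcal K_{f_i''}(\cdot,h)\,dh,\qquad 
\varphi_i'=\int_{[H]}\overline{\mathcal K_{f_i'}(h,\cdot)\,\phi(h)}\,dh .$$
These integrals converge in $L^2_{\rm cusp}$, because $[H]$ has finite volume and $\phi$ is bounded. Composing kernels gives
$$J_k=q^{nk}\sum_i\langle A^k\varphi_i'',\varphi_i'\rangle .$$

*3. The spectrum.* By Lemma 3.1, $A$ is unitary on the image of $R(e_\xi\otimes e_{\xi^{-1}})$, which contains the vectors $\varphi_i''$. On each irreducible summand of $L^2_{\rm cusp}$ it satisfies a polynomial equation, by admissibility at $\mathfrak q$. So the cuspidal part of this image has an orthonormal basis of eigenvectors. Expanding in that basis gives the formula, and Cauchy–Schwarz gives $\sum|c_j|<\infty$.

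The function $k\mapsto\sum c_jz_j^k$ is almost periodic on $\mathbb Z$. It is therefore within $\frac12|J_0|$ of its value $J_0$ at zero on a set with bounded gaps. ∎

## 5. Estimates for the orbital terms

In this section $k\ge1$, and $\gamma$ is $k$-admissible.

### 5.1. A single orbit

**Proposition 5.1.** *We have*
$$J_{k,\gamma}\ll Z^\epsilon D_E^{1/2-\delta_0}\,N\mathfrak c^{1/2}\alpha(\mathfrak c). \tag{5.1}$$
*In particular, $J_{k,\gamma}\ll Z^{1-2\delta_0+\epsilon}$.*

*Proof.* Write $W=W_\gamma$ and $\chi=\chi_\gamma$.

*1. Level zero.* Suppose that $h$ has level $0$ at every $v\notin S$ and lies in $T_vb_vC_v$ for $v\in S$. Apply (S1) to the translate of $\phi$ by $h$.

At $v\in S$ the character is trivial. The local integral is then a $T_{0,v}$-integral for a vector in the compact set $C_v\phi_v$, so it is bounded. Outside $S$, the local factor is $1$ if $E_v$ is unramified and $O(1)$ otherwise. The class number formula gives $\operatorname{vol}[T]\asymp D_E^{1/2}L(1,\eta_E)$. By (S3),
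$$|W(h)|^2\ll D_E^{1/2+\epsilon}\,|L(\tfrac12,\pi_E\otimes\chi)|\ll D_E^{1-2\delta_0+\epsilon}. \tag{5.2}$$

*2. Higher levels.* Fix $v\notin\Sigma$ and the components of $h$ away from $v$. Put $\eta=1,-1,0$ according as $v$ is split, inert or ramified in $E$. The set of level $i$ in $T_v\backslash H_v$ has measure $m_i$, where
$$m_0=1,\qquad m_i=(q_v-\eta)q_v^{i-1}\quad(i\ge1).$$

On the tree, $W$ is an eigenfunction of the adjacency operator, with eigenvalue $\lambda$ say. Let $o_0,o_1,\dots$ be a ray with $o_i$ of level $i$. The neighbours of $o_i$ of level $i+1$ lie in one orbit of $\mathfrak o_{E_v}^\times$, and $\chi$ is trivial on this group. Hence
$$\lambda W(o_0)=bW(o_0)+m_1W(o_1),\qquad \lambda W(o_i)=W(o_{i-1})+q_vW(o_{i+1})\quad(i\ge1).$$
Here $b$ is a sum of $1+\eta$ values of $\chi_v$, so $|b|\le2$. These relations give
$$\sum_{i\ge0}m_iW(o_i)X^i=\frac{1-bX+\eta X^2}{1-\lambda X+q_vX^2}\,W(o_0).$$
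The reciprocal roots of the denominator have absolute value at most $q_v^{1/2}\alpha_v$. Therefore, for $c\ge1$,
$$\sum_{i\le c}m_i|W(o_i)|\le4(c+1)^2\big(q_v^{1/2}\alpha_v\big)^c\,|W(o_0)|. \tag{5.3}$$

*3. Conclusion.* The function $|W|$ is $T(\mathbb A)$-invariant, and $\Phi^{(k)}\ll1$. Use the support conditions of §3.3, apply (5.3) at each prime dividing $\mathfrak c$, and then apply (5.2). This proves (5.1). By (S4) and $\delta_0\le\frac18$,
$$D_E^{1/2-\delta_0}N\mathfrak c^{1/2}\alpha(\mathfrak c)\le\big(D_EN\mathfrak c^2\big)^{1/2-\delta_0}. \tag{5.4}$$
The last assertion now follows from (3.3). ∎

### 5.2. Characters of smaller order

**Proposition 5.2.** *The orbits for which $\chi_\gamma$ has order less than $n$ satisfy*
$$\sum_\gamma|J_{k,\gamma}|\ll Z^{1-2\delta_0/n+\epsilon}.$$

*Proof.* *1. Extraction of a root.* By Proposition 2.3, $y^{n/p}\in E'^{\times n}$ for some prime $p\mid n$. Every $(n/p)$-th root of unity in $E'$ is a $p$-th power. Hence $y=z^p$ for some $z\in E'^\times$.

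The $p$-th roots of unity of $E'$ lie in $F'$, and $zz^\iota$ is one of them. Since $p$ is odd, we may modify $z$ so that $zz^\iota=1$. The $p$-th root of unity $z\bar z$ is then both fixed and inverted by $\iota$, so it is $1$. Thus
$$\tau_1=z+z^{-1}\in F.$$

Put $Y=Z^{1/p}$. The element $\tau_1$ is integral outside $\Sigma$, is bounded at the places of $S$, and has $|\tau_1|_{\mathfrak q}=Y$. There are $O(Y)$ such elements. Each determines $\tau$, and hence the orbit.

*2. The conductor.* The element $(z-z^{-1})/\vartheta$ lies in $E$, has trace zero, and is integral outside $\Sigma$. So $(\tau_1^2-4)\mathfrak o_\Sigma=\mathfrak d_E\mathfrak c_1^2$ with $\mathfrak c_1$ integral. Moreover
$$\tau^2-4=(\tau_1^2-4)\,r^2,\qquad r=\frac{z^p-z^{-p}}{z-z^{-1}}\in\mathfrak o_\Sigma .$$
Writing $\mathfrak r=r\mathfrak o_\Sigma$, we obtain
$$\mathfrak c=\mathfrak c_1\mathfrak r,\qquad D_EN\mathfrak c_1^2\ll Y^2,\qquad N\mathfrak r\ll Y^{p-1}.$$
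Apply (5.1), and then (5.4) with $\mathfrak c_1$ in place of $\mathfrak c$. This gives
$$J_{k,\gamma}\ll Y^{(p+1)/2-2\delta_0+\epsilon}\,\alpha(\mathfrak r). \tag{5.5}$$

*3. Summation.* We claim that
$$\sum_{\tau_1}\alpha(\mathfrak r)\ll Y^{(p-1)/2+\epsilon}. \tag{5.6}$$
For $p\ge5$, the first part of (S4) bounds the sum by $O(Y^{1+(p-1)/4})$, which suffices.

For $p=3$ we have $r=(\tau_1-1)(\tau_1+1)$. At $v\in S$, the bound $|\tau^2-4|_v\gg1$ forces $|\tau_1\pm1|_v\asymp1$. Also $|\tau_1\pm1|_{\mathfrak q}=Y$. So the ideals $(\tau_1\pm1)\mathfrak o_\Sigma$ have norm $O(Y)$. Each occurs for only $O(1)$ values of $\tau_1$, since the ratio of two such generators has bounded height. Cauchy–Schwarz and the second part of (S4) now give (5.6).

By (5.5) and (5.6), the prime $p$ contributes $O(Y^{p-2\delta_0+\epsilon})$. Summing over $p\mid n$ proves the proposition. ∎

## 6. Proof of the main theorem

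*Proof of Theorem 1.1.* Take $k$ large in the set given by Proposition 4.1. By Propositions 3.3 and 5.2,
$$\sum_{\chi_\gamma\text{ of order }n}|J_{k,\gamma}|\gg Z.$$
By Proposition 5.1, the number of nonzero terms is $\gg Z^{2\delta_0-\epsilon}$. For each of them $W_\gamma\ne0$, so (S1) gives $L(\frac12,\pi_E\otimes\chi_\gamma)\ne0$. Proposition 3.2 supplies the local conditions, and (3.3) gives $D_E\ll Z^2$.

Each field $E$ comes from $O(1)$ orbits. Indeed, $y\in E'$ is a unit outside $\Sigma$, has absolute values $\asymp1$ above $S$, and has valuations $\pm nk$ above $\mathfrak q$. The ratio of two such elements with the same signs has bounded height and bounded degree. Northcott's theorem bounds the number of ratios independently of $E$.

The available values of $k$ have bounded gaps. For every large $X$ we may therefore choose $Z^2\asymp X$ so that all these fields have $D_E\le X$. The theorem follows with any $\delta<\delta_0$. ∎

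*Proof of Corollary 1.2.* (a) By (S2), choose a nontrivial quadratic character $\eta_1$ with $L(\frac12,\pi\otimes\eta_1)\ne0$. Apply Theorem 1.1 to $\pi\otimes\eta_1$, with $\eta_0=\eta_1$. Take $S$ to contain the archimedean places and the primes where $\eta_1$ ramifies.

For the resulting fields, $\eta_1\circ N_{E/F}$ is trivial above $S$, unramified elsewhere, and trivial on $\mathbb A^\times$. It has order two unless $\eta_E=\eta_1$. Its product with $\chi$ is the required character.

(b) Take $n=3$ and $\eta_0=1$. The character $\chi$ cuts out an unramified cubic extension of $E$, which is Galois over $F$ with group $S_3$. A cubic subextension $K/F$ has $\mathfrak d_K=\mathfrak d_E$, and
$$L(s,\pi_K)=L(s,\pi)\,L(s,\pi_E\otimes\chi).\qquad∎$$

## 7. The Eisenstein period

We now prove Theorem 1.3, discarding the choices of Section 3. By (S1), choose $B\supset F'$ and a factorizable $\phi\in\pi^B$ with nonzero period over $T=F'^\times/\mathbb G_m$.

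### 7.1. The period and its unfolding

Identify $B'$ with $\mathrm M_2(F')$ so that $T$ becomes diagonal. Write $a$ for $\operatorname{diag}(a,1)$. Then $T=\{a:a\bar a=1\}$, and the diagonal torus has lifts $d(a)$ satisfying (2.2). Let $P$ be the upper triangular subgroup of $G$ and $N$ its unipotent radical. Let $w\in H(F)$ represent the nontrivial Weyl element of $T$.

Put $A_v=T_v\cdot(F_v'^\times)^n$. Lift $T_v$ by Lemma 2.1, and lift $a^n$ to $d(a)^n=d(a^n)$. These lifts commute and agree on the intersection $T_v^n$, so they define a lift of $A_v$. By (2.1), the images of $T_v$ and $F_v^\times$ are complementary isotropic subgroups of $F_v'^\times/F_v'^{\times n}$. Hence $\mu A_v$ is maximal abelian in the covering torus.

Let $\mathcal I_v(s)$ be the principal series of smooth genuine functions on $\widetilde G_v$ with
$$f(uag)=|a|_{F_v'}^{1/2+s}f(g)\qquad(u\in N_v,\ a\in A_v).$$
For almost all $v$ it has a spherical vector $f_v^\circ$, supported on $\mu N_vA_vK_v'$, with $f_v^\circ(1)=1$. For $f\in\bigotimes_v'\mathcal I_v(s)$, put
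$$\mathcal E(g,f,s)=\sum_{\gamma\in P(F)\backslash G(F)}\ \sum_{m\in F^\times/F^{\times n}}f(m\gamma g).$$

The inner sum is locally finite. It defines a left $P(F)$-invariant function, because $F'^\times=F^\times T(F)F'^{\times n}$. Thus $\mathcal E$ is an ordinary Eisenstein series on the cover. It continues meromorphically and satisfies
$$\mathcal E(g,f,s)=\mathcal E(g,M(s)f,-s),$$
where $M(s)=\bigotimes_vM_v(s)$ is the continuation of $\int_Nf(wug)\,du$ [MW, IV.1.8, IV.1.10; KP]. The same then holds for the period
$$\mathcal Z(f,s)=\int_{[H]}\mathcal E(h,f,s)\,\phi(h)\,dh .$$

The set $P(F)\backslash G(F)$ consists of the $F'$-points of the conic of $B$. The points that are not $F$-rational correspond to embeddings $F'\to B$. They form one $H(F)$-orbit, with stabilizer $T(F)$. The rational points, if there are any, contribute zero by cuspidality. So for $\operatorname{Re}s$ large,
$$\mathcal Z(f,s)=\sum_m\int_{T(\mathbb A)\backslash H(\mathbb A)}f(mh)\,W_m(h)\,dh,\qquad W_m(h)=\int_{[T]}\phi(th)\,(m,t)^2\,dt. \tag{7.1}$$
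Under $t=z/\bar z$, the character is $z\mapsto(m,z)^4$, the Kummer character of $m^4$.

Suppose that Theorem 1.3 is false. By (S1), $W_m$ then vanishes identically outside a finite set $\mathcal M$ of classes, and $1\in\mathcal M$. Choose a finite set $S$ outside which all the data, including $w$, are unramified. Take it so large that $\mathcal M$ is represented by $S$-units and injects into $\prod_{v\in S}F_v^\times/F_v^{\times n}$. This is possible since $n$ is odd.

**Lemma 7.1.** *There is a section $f$, spherical outside $S$, with $\mathcal Z(f,s)\not\equiv0$.*

*Proof.* For $v\in S$, take $f_v$ supported on the open set $\mu N_vA_vH_v$, with restriction to $T_v\backslash H_v$ a fixed bump function near the identity. Then $f_v(mh)=0$ unless $m\in F_v^{\times n}$. So only $m=1$ contributes to (7.1).

For $v\notin S$ and $h$ of level $i$, we have $|f_v^\circ(h)|\le q_v^{-i(1+2s)}$ for real $s$. Also $f_v^\circ=1$ on $T_vK_v$. By dominated convergence, as $s\to+\infty$ the period tends to a weighted integral of $W_1$ near the identity. This is nonzero if the supports are small.

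Now fix a large $s$, approximate the archimedean components by vectors finite under a maximal compact subgroup, and extend to a flat section. ∎

### 7.2. The local calculation

Let $v\notin S$ be inert in $F'$, and now write $q=q_v$. Since $q\equiv-1\pmod n$, every unit of $F_v$ is an $n$-th power. Thus $A_v$ consists of the elements whose valuation is divisible by $n$.

Consider the functions in $\mathcal I_v(s)$ that are supported on $\mu N_vA_vK_v'$ and fixed by the first congruence subgroup. They are identified with functions on $\mathbb P^1(\mathbb F_{q^2})$. They form the sum of the trivial and Steinberg $K'_v$-types, each of which occurs once in $\mathcal I_v(s)$.

Let $f_v^1$ be the characteristic function of the $K_v$-orbit of the identity coset. This orbit consists of the $q^2-q$ non-rational points. Then
$$f_v^{\rm St}=f_v^1-\rho f_v^\circ,\qquad \rho=\frac{q^2-q}{q^2+1},$$
has Steinberg type.

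*The intertwining operator.* Put $z=q^{-4ns}$. The Gindikin–Karpelevich formula for the cover [KP, Mc] says that $M_v(s)$ acts on $f_v^\circ$ by $(1-q^{-2}z)/(1-z)$. In the integral defining $M_v(s)f(1)$, the part over $N(\mathfrak o_v')$ is $q^{-2}$ times the sum of $f$ over the other points of $\mathbb P^1(\mathbb F_{q^2})$. The remaining part is a fixed multiple of $f(1)$.

The Steinberg eigenvalue is therefore the spherical one minus $1+q^{-2}$. The ratio of the two is
$$r(s)=\frac{z-q^{-2}}{1-q^{-2}z}.$$

*The period.* For $m\in\mathcal M$, the element $m$ is a unit $n$-th power at $v$. So $W_m$ is a $T_v$-invariant eigenfunction on the tree of $H_v$. Since $T_v$ is transitive on each sphere about the base vertex, $W_m$ is a multiple of the zonal spherical function $\omega$ of $\pi_v$. Hence (7.1) depends on $f_v$ only through $\int_{H_v}f_v(h)\omega(h)\,dh$.

For $f_v^1$ this integral is $1$, because $f^1_v$ restricts on $H_v$ to the characteristic function of $K_v$. Indeed, seen from any other vertex of the tree of $H_v$, the end fixed by $P$ lies in a rational direction.

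For $f_v^\circ$ the integral is
$$\mathcal L(s)=\sum_{j\ge0}\lambda_{nj}\,q^{-nj(1+2s)},\qquad\text{where}\quad\sum_{i\ge0}\lambda_iX^i=\frac{1-X^2}{(1-\beta_1X)(1-\beta_2X)} .$$
Here $\lambda_i$ is the Hecke eigenvalue of the sphere of radius $i$, and $\beta_1\beta_2=q$.

To verify this, take $h$ at distance $i$. Its Iwasawa torus component has valuation $i$, so $f_v^\circ(h)=0$ unless $n\mid i$. If $n\mid i$, then $f_v^\circ(h)=c\,q^{-i(1+2s)}$ with $c\in\mu$. The automorphism $g\mapsto w\bar gw^{-1}$ preserves $N_v$, $A_v$ and $K_v'$, and it inverts $\mu$. It sends $h$ to $whw^{-1}\in T_vhK_v$. Hence $c=c^{-1}$, and so $c=1$.

### 7.3. Comparison

Replacing $f_v^\circ$ by $f_v^{\rm St}$ multiplies $\mathcal Z(f,s)$ by $\mathcal L(s)^{-1}-\rho$, whatever the other components of $f$ are. The functional equation and Lemma 7.1 therefore give an identity of rational functions,
$$r(s)^{-1}\big(\mathcal L(s)^{-1}-\rho\big)=\mathcal L(-s)^{-1}-\rho. \tag{7.2}$$

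By (S4), we may order the parameters so that $q^{1/4}\le|\beta_2|\le q^{1/2}$. For $i\ge1$,
$$\lambda_i=\frac{(\beta_1-\beta_1^{-1})\beta_1^i-(\beta_2-\beta_2^{-1})\beta_2^i}{\beta_1-\beta_2}.$$
Choose $s$ with $q^{-(1+2s)}=\beta_2^{-1}$. Then $\mathcal L$ has a pole at $s$ in all cases:

- if $\beta_1^n\ne\beta_2^n$, the coefficient of $\beta_2^i$ is nonzero;
- if $\beta_1^n=\beta_2^n$ and $\beta_1\ne\beta_2$, the two coefficients have sum $1+q^{-1}$;
- if $\beta_1=\beta_2$, the pole is double.

At this point $|z|=|q/\beta_2|^{2n}\ge q^3$. So $r(s)^{-1}=O(q^{-2})$, and the left side of (7.2) is $O(q^{-2})$.

On the other hand, $|\lambda_i|\le2(i+1)|\beta_1|^i$ and $|\beta_1q^{-(1-2s)}|=q^{-1}$. The series for $\mathcal L(-s)$ therefore converges, and $\mathcal L(-s)=1+O(q^{-3})$. The right side of (7.2) is
$$\frac{q+1}{q^2+1}+O(q^{-3}).$$
The implied constants depend only on $n$. For large $q$ this is a contradiction, which proves the first assertion of Theorem 1.3.

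For the last assertion, let $K=\mathbb Q(\sqrt[3]m)$ with $m$ not a cube. Then $L(s,\pi_K)=L(s,\pi)L(s,\pi_{F'}\otimes\chi_m)$, and the hypothesis gives $L(\frac12,\pi)\ne0$. ∎
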